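\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem*{assumption}{Assumption A}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Gaussian fluctuations of the geodesic watermelon]{Gaussian fluctuations and GUE universality for the geodesic watermelon in last passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

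\begin{abstract}
Attach independent values of a common law to the vertices of an $n\times m$ lattice rectangle, $m\le n$. A $k$-geodesic watermelon is a heaviest collection of $k$ disjoint upright paths across the rectangle. For exponential values, its weight is distributed as the sum of the $k$ largest eigenvalues of a Wishart matrix. We study its fluctuations when $k$ is a positive fraction of $m$, for a class of laws that contains all log-concave ones, with no integrable structure and no hypothesis on the limit shape. We prove that the weight is asymptotically Gaussian, with variance of order $mn$, for every aspect ratio, the square included. If $m/n\to0$, however slowly, the limiting covariance is exactly that of the Gaussian unitary ensemble. The proofs rest on a stability property of watermelons, which we derive by showing that two competing watermelons are locally separated by at most one domain wall. We also prove that the smallest increments of watermelon weight in the square have the local statistics of the Laguerre unitary ensemble.
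\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Let $1\le k\le m\le n$, and give the vertices $v$ of $R=\{1,\dots,n\}\times\{1,\dots,m\}$ independent values $\xi_v$ of law $\nu$. A \emph{family} is a collection of $k$ disjoint upright paths, the $i$th of which runs from $(1,i)$ to $(n,m-k+i)$. Its weight is the sum of the values that it covers. We write $X^k$ for the largest weight, and call a maximizer a \emph{$k$-geodesic watermelon}. Thus $X^1$ is the passage time of last passage percolation (LPP). When the values are non-negative, the endpoints may be left free without changing $X^k$ \cite[Proposition 2.2 and its proof]{BGHH}. By Greene's theorem \cite{Gr}, the increments $Y_k=X^k-X^{k-1}$ are then the row lengths of the Robinson-Schensted-Knuth shape of the array $\xi$.

If $\nu$ is exponential, then $(Y_1,\dots,Y_m)$ is distributed as the spectrum of a complex Wishart matrix, that is, as the Laguerre unitary ensemble (LUE) \cite{J00,Do}. Random matrix theory then gives Tracy-Widom fluctuations for $X^1$. It gives Gaussian fluctuations for $X^k$ when $k$ is proportional to $m$, as in the theorems of Johansson \cite{J98} for eigenvalues and of Kerov \cite{IO} for Young diagrams. A central question in the subject is how much of this behaviour persists for a general law $\nu$.

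Basu, Ganguly, Hammond and Hegde \cite{BGHH} approached this question by geometry. They showed that the watermelon in the $n\times n$ square has a weight deficit of order $k^{5/3}n^{1/3}$ and a width of order $k^{1/3}n^{2/3}$, for $k$ up to a small multiple of $n$, and they deduced rigidity estimates for the points $Y_k$. Their theorems assume curvature of the limit shape and tail bounds for $X^1$, hypotheses which they verify in exactly solvable models. Watermelons in the scaling limit of those models are studied in \cite{DZ,DS}.

Unconditional limit laws are available in thin rectangles. There one may replace the rows by Brownian motions, for which the $Y_k$ are eigenvalues of the Gaussian unitary ensemble (GUE) \cite{Ba,Do}. This method, due to Baik and Suidan \cite{BS} and to Bodineau and Martin \cite{BM} and developed in \cite{MZ}, treats $X^1$ for $m$ below $n^{3/7}$. When $k$ is proportional to $m$, it makes an error at each of order $m^2$ vertical steps, while the fluctuation has order $\sqrt{mn}$. It is therefore confined to $m\ll n^{1/3}$. For a positive density of paths outside integrable settings, Johnston and O'Connell \cite{JO} found the order of the free energy, and Sj\"ostrand \cite{Sj} proved a law of large numbers for random permutations. The physics literature predicts extensive cumulants, and hence Gaussian fluctuations \cite{EK,MSK}.

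We prove Gaussian fluctuations for every aspect ratio, and we identify them with those of the GUE in the whole range $m=o(n)$.

\subsection{Assumption and statements}
Our hypothesis concerns the law of a single vertex.

\begin{assumption}
The law $\nu$ is that of $\Phi(Z)$, where $Z$ is a standard Gaussian variable, $\Phi$ is locally absolutely continuous, $\Phi'>0$ almost everywhere, and $\E\,\Phi'(Z)^4<\infty$.
\end{assumption}

It holds for every law with a log-concave density, for gamma and log-normal laws, and for Pareto laws of tail index greater than four. It implies that $\nu$ has a finite fourth moment. We write $\sigma^2$ for the variance of $\nu$.

For $\alpha\in(0,1)$, let $\theta_\alpha\in(0,\pi)$ solve $\theta-\sin\theta\cos\theta=\pi\alpha$. The semicircle law on $[-2,2]$ has mass $\alpha$ to the right of $2\cos\theta_\alpha$.

\begin{maintheorem}[GUE universality]\label{t.gue}
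Suppose that Assumption A holds, that $m\to\infty$ and that $m/n\to0$. Then the process
\[
\frac{X^{\lfloor\alpha m\rfloor}-\E X^{\lfloor\alpha m\rfloor}}{\sigma\sqrt{mn}},\qquad\alpha\in(0,1),
\]
converges in finite-dimensional distributions, and in covariance, to the centred Gaussian process with covariance
\begin{equation}\label{e.K}
\mathcal K(\alpha,\beta)=\frac2{\pi^2}\int_0^{\theta_\alpha}\!\!\int_0^{\theta_\beta}
\sin\varphi\,\sin\psi\,\log\left|\frac{\sin\frac{\varphi+\psi}2}{\sin\frac{\varphi-\psi}2}\right|d\psi\,d\varphi .
\end{equation}
\end{maintheorem}

The function $\mathcal K$ is the limiting covariance of the partial sums of GUE eigenvalues. Its logarithmic kernel is the Green function of the half-plane restricted to the unit semicircle.

Call a sequence of triples $(k,m,n)$ \emph{admissible} if $m\to\infty$, $m\le n$, and $\varepsilon m\le k\le(1-\varepsilon)m$ for some fixed $\varepsilon>0$.

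\begin{maintheorem}[Gaussian fluctuations for every aspect ratio]\label{t.clt}
Suppose that Assumption A holds. Along any admissible sequence, $\Var(X^k)/(mn)$ is bounded away from zero and infinity, and
\[
\frac{X^k-\E X^k}{\sqrt{\Var X^k}}
\]
converges in total variation to a standard Gaussian variable. In particular, this holds for the $\lfloor\alpha n\rfloor$-geodesic watermelon in the $n\times n$ square, for each $\alpha\in(0,1)$.
\end{maintheorem}

The last result concerns local statistics of the points $Y_k$. It is independent of the other two and much simpler.

\begin{maintheorem}[Hard edge universality]\label{t.hard}
Suppose that $\nu$ is supported on $[0,\infty)$ and has a density $f$ with $f(x)=1+O(x)$ as $x\downarrow0$. Let $m=n$ and $j=o(n^{2/7})$. Then the total variation distance between $(Y_n,\dots,Y_{n-j+1})$ and the $j$ smallest points of the $n\times n$ LUE tends to zero. In particular, the points $4nY_k$ converge to the Bessel point process of parameter zero.
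\end{maintheorem}

\begin{remark}
The range $m=o(n)$ in Theorem~\ref{t.gue} cannot be enlarged. If $m/n\to c>0$ and $\nu$ is exponential, the covariance is given by \eqref{e.K} with $\theta_\alpha$ determined by the Marchenko-Pastur law instead. For general $\nu$ and a fixed aspect ratio, we do not prove that $\Var(X^k)/(mn)$ converges. Our results also leave open the regime $k=o(m)$.
\end{remark}

\subsection{Related methods}
Central limit theorems for disordered lattice systems are known for the random field Ising model \cite{C19} and the monomer-dimer model \cite{LS,KR}. In those models, a boundary condition can be changed at a cost proportional to the perimeter. This fails for disjoint paths, whose number is conserved.

We overcome this difficulty by adapting two ideas from the theory of spin systems. One is the argument of Newman and Stein \cite{NS} that two ground states of the planar spin glass differ by at most one domain wall; it includes a count in the manner of Burton and Keane \cite{BK}. The other is the Imry-Ma argument, made rigorous by Aizenman and Wehr \cite{AW} and quantitative in \cite{DHP}. The stability property that results is a weak form of Aldous's asymptotic essential uniqueness \cite{Al}. We make essential use of dual potentials, which also underlie Mordant's central limit theorem for the assignment problem \cite{Mo}.

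\section{Watermelon height functions}\label{s.height}

Every family covers $k(n+m-k)$ vertices. Except in Section~\ref{s.hard}, we may therefore assume that $\E\xi_v=0$ and $\E\xi_v^2=1$. We write $\xi_v=\Phi(Z_v)$, where the $Z_v$ are independent standard Gaussians. The notation $\ip fg_Q$ means $\sum_{v\in Q}f_vg_v$, and we omit $Q$ when it equals $R$.

\subsection{The polytope and its dual}
We label a vertex by $(s,i)$, where $i$ is its row and $s$ is the sum of its coordinates minus $k+1$. Every family covers the vertices with $s\le0$ and those with $s\ge T:=n+m-2k$. The other vertices form a hexagon $\mathsf H$. A step from $(s,i)$ to $(s+1,i+1)$ is a \emph{jump}, a step to $(s+1,i)$ is a \emph{stay}, and an uncovered vertex is a \emph{hole}.

For $0\le s\le T$, the \emph{height} $H(s,i)$ of a family is the number of its paths that lie above row $i$ at time $s$. The indicator of the covered vertices is $x(s,i)=H(s,i-1)-H(s,i)$. The indicators of a hole, a jump and a stay at $(s,i)$ are
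\[
e_0=1-x(s,i),\qquad e_1=H(s+1,i)-H(s,i),\qquad e_2=H(s,i-1)-H(s+1,i).
\]
We write $e=(e_0,e_1,e_2)$. The values of $H$ \emph{on} a set of vertices are those needed to compute $e$ there.

Let $\cP$ be the set of real functions $H$ that have the boundary values common to all families and satisfy $e\ge0$. We identify $H$ with its field $x\in[0,1]^R$, which equals one off $\mathsf H$. Since $H=\int_0^1\lfloor H+h\rfloor\,dh$, the polytope $\cP$ is the convex hull of the families, and $X^k=\max_{x\in\cP}\ip\xi x$. The condition $e\ge0$ is preserved by adding constants and by taking maxima and minima.

Split each vertex $v$ into two \emph{nodes} $v^-$ and $v^+$, joined by a hole edge. For each step from $v$ to $v'$, join $v^+$ to $v'^-$ by a jump or stay edge. Keep only $v^+$ at time $0$ and only $v^-$ at time $T$. We obtain a piece of the honeycomb lattice, whose perfect matchings are the fields $e$ of the families.

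Let $x$ be an optimal family for some values $w$. By duality for bipartite matching, there is a \emph{potential} $\Psi$ on the nodes whose \emph{slacks}
\begin{equation}\label{e.slack}
r(v^-v^+)=w_v-\Psi(v^+)+\Psi(v^-),\qquad r(v^+v'^-)=\Psi(v'^-)-\Psi(v^+)
\end{equation}
are non-negative and vanish on the matching of $x$. We write $r=(r_0,r_1,r_2)$ for the three slacks at a vertex. Any real height function with the correct boundary values, whether or not it lies in $\cP$, has a field $y$ that satisfies
\begin{equation}\label{e.dual}
\ip w{x-y}=\ip r{e(y)}.
\end{equation}

The symmetric difference of the matchings of two families consists of disjoint cycles, called \emph{walls}. We orient them so that edges of the first matching lead from a minus node to a plus node. The difference of the two heights takes constant values $c$ and $c+1$ on the two sides of a wall. We call $c$ the \emph{level} of the wall.

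\subsection{Cells and three basic estimates}
All our assertions concern limits along arbitrary admissible sequences, so we may pass to subsequences. We thus assume that either $n/m$ is bounded, in which case we set $\tau=1$, or $n/m\to\infty$, in which case we set $\tau=\lfloor n/m\rfloor$. Constants may depend on $\nu$, on $\varepsilon$ and, in the first case, on the bound for $n/m$. In both cases $mn$ has order $m^2\tau$.

A \emph{cell} is a set $\{(s,i):a\tau\le s<(a+1)\tau\}$, indexed by $(a,i)\in\Z^2$. The hexagon contains order $m^2$ cells, and a family has order $m^2$ jumps. We measure distance by $\max(|\Delta s|/\tau,|\Delta i|)$. Given a root cell, $Q_L$ denotes the square of $(2L+1)^2$ cells centred on it, and $|Q_L|$ is the number of its vertices.

The \emph{depth} of $(s,i)\in\mathsf H$ is the least of the nine numbers
\[
k,\quad m-k,\quad n-k,\quad s,\quad T-s,\quad i,\quad m-i,\quad s-i+k,\quad n-k-s+i .
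\]
The vertices of depth less than $\delta m$ make up a fraction $O(\delta)$ of $\mathsf H$.

\begin{lemma}[An interior point]\label{l.interior}
There is a deterministic $x^*\in\cP$ for which $e_0$, $\tau e_1$ and $e_2$ are all at least $c(d-1)/m$ at each vertex of depth $d$.
\end{lemma}

\begin{proof}
Consider three collections of families, each indexed by an integer $j$. In the first, every path makes $j\le n-k$ stays, then all of its jumps, and then its remaining stays. In the second, jumps and stays exchange roles, and $j\le m-k$. In the third, the lowest $j\le k$ paths make all their stays first, and the other paths make all their jumps first.

A vertex of depth $d$ carries a jump for at least $d-1$ members of the first collection, a stay for at least $d-1$ members of the second, and a hole for at least $d-1$ members of the third. Average over each collection, and then average the three results.
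\end{proof}

For an interval $B$ in a row, let $V_B^4$ be the maximum of $\sum_I|\sum_{v\in I}\xi_v|^4$ over collections of disjoint subintervals $I$ of $B$. L\'epingle's inequality \cite{Le} bounds the $L^4$ norm of the $4$-variation of a martingale by a constant times that of its final value. Hence $\E V_B^4\le C|B|^2$.

\begin{lemma}[Weight and variation]\label{l.var}
Let $\mathcal B$ be a collection of disjoint intervals in rows. Let $y$ take values in $[0,1]$ and have total variation $J$ along these intervals. Then
\[
\sum_{B\in\mathcal B}|\ip\xi y_B|\le\Big(\sum_{B\in\mathcal B}V_B^4\Big)^{1/4}\big(|\mathcal B|+J\big)^{3/4}.
\]
\end{lemma}

\begin{proof}
Let $J_B$ be the variation of $y$ along $B$. The set $\{y>h\}\cap B$ is a union of $j(h)$ intervals, where $\int_0^1j(h)\,dh\le1+J_B$. Its weight is at most $V_B\,j(h)^{3/4}$ in absolute value. Jensen's inequality gives $|\ip\xi y_B|\le V_B(1+J_B)^{3/4}$, and H\"older's inequality completes the proof.
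\end{proof}

For $y\in\cP$ we have $|y(s+1,i)-y(s,i)|\le e_1(s,i)+e_1(s,i-1)$. So the variation along an interval is bounded by two increments of the height. The total variation along all rows is at most $2m^2$. It follows that
\begin{equation}\label{e.max}
\E\max_{y\in\cP}|\ip\xi y|\le Cm^2\sqrt\tau .
\end{equation}

An affine function $\ell$ of $(s,i)$ is \emph{$\kappa$-regular} if $e_0(\ell)$, $\tau e_1(\ell)$ and $e_2(\ell)$ lie in $[\kappa,1/\kappa]$.

\begin{lemma}[Pasting]\label{l.paste}
Let $Q_{3L}\subset\mathsf H$, $L'\le2L$ and $1/L\le\delta\le\kappa/10$. Let $H\in\cP$, and let $F$ be a function on $Q_{3L}$ with $e(F)\ge0$. Suppose that $H$ and $F$ are both within $\delta L$ of a $\kappa$-regular $\ell$ on $Q_{3L}$. Then some element of $\cP$ equals $F$ on $Q_{L'}$, equals $H$ at distance greater than $2\delta L/\kappa$ from $Q_{L'}$, and is within $\delta L$ of $\ell$ on $Q_{3L}$.
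\end{lemma}

\begin{proof}
Let $D$ be $\kappa$ times the distance to $Q_{L'}$, so that $e(\ell\pm D)\ge0$. Put
\[
F_-=F\wedge(\ell+\delta L-D),\qquad F_+=F\vee(\ell-\delta L+D).
\]
Both functions equal $F$ on $Q_{L'}$, and $F_-\le H\le F_+$ where $D\ge2\delta L$. Take $(H\vee F_-)\wedge F_+$ on $Q_{3L}$, and $H$ elsewhere.
\end{proof}

We call this operation \emph{pasting $F$ into $H$ on $Q_{L'}$}.

\section{The principal tool and the ideas of the proofs}\label{s.tool}

\subsection{Stability in predictable directions}
Fix $t\in[0,1)$. Let $U$ be a second field such that the pairs $(Z_v,U_v)$ are independent standard Gaussian pairs with correlation $t$. We regard functions of $U$ as predictable, since $Z$ keeps a fixed share of its randomness when $U$ is known. Let $x^0$ denote the watermelon, which is almost surely unique.

\begin{proposition}\label{p.stable}
Along an admissible sequence, let $u$ be $U$-measurable fields with $|u_v|\le\Phi'(U_v)$, and put $g_v=u_v\Phi'(Z_v)$.
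\begin{enumerate}
\item We have $\E\big|\ip g{x^0}-\E[\ip g{x^0}\mid U]\big|=o(mn)$.
\item If $y\in\cP$ is random and $\E\ip\xi{x^0-y}=o(m^{3/2}n^{1/2})$, then $\E|\ip g{x^0-y}|=o(mn)$.
\end{enumerate}
\end{proposition}

We derive this from a statement about small biases. Let $u$ be $U$-measurable with $|u_v|\le1$, and let $G$ be a bounded Lipschitz function. Put
\[
b_v=u_vG(\xi_v),\qquad\xi^\lambda=\xi+\lambda\tau^{-1/2}b,\qquad\gamma=\E|G(\xi_v)-\Phi'(Z_v)| .
\]
We only use $\lambda$ so small that $\xi^\lambda_v$ is strictly increasing in $Z_v$ for given $U$. The values $\xi^\lambda$ then have an almost surely unique optimal family $x^\lambda$. The quantity $\ip b{x^\lambda}$ is non-decreasing in $\lambda$.

\begin{proposition}\label{p.kink}
Along an admissible sequence,
\[
\lim_{\lambda\downarrow0}\,\limsup\,\frac1{mn}\E\ip b{x^\lambda-x^{-\lambda}}\le4\gamma .
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{p.stable} from Proposition~\ref{p.kink}]
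Truncating $u$ at height $M$ changes $g$ by at most $mn\,\E[\Phi'(Z_v)\Phi'(U_v);\Phi'(U_v)>M]$ in expected $\ell^1$ norm. So we may suppose that $u$ is bounded, and then that $|u_v|\le1$. Since $\Phi$ is injective, we can choose $G$ to make $\gamma$ as small as we wish. Replacing $g$ by $b$ causes an error of at most $2\gamma mn$ in each assertion.

Fix $\lambda>0$. The difference quotient
\[
D=\lambda^{-1}\sqrt\tau\,\big(\ip{\xi^\lambda}{x^\lambda}-\ip\xi{x^0}\big)
\]
lies between $\ip b{x^0}$ and $\ip b{x^\lambda}$. By the Efron-Stein inequality, $\E\Var(D\mid U)\le C\lambda^{-2}\tau mn=o(m^2n^2)$. Also, optimality of $x^{\pm\lambda}$ and of $x^0$ gives
\[
\ip b{x^{-\lambda}}-\lambda^{-1}\sqrt\tau\ip\xi{x^0-y}\le\ip by\le\ip b{x^\lambda}+\lambda^{-1}\sqrt\tau\ip\xi{x^0-y}.
\]
Thus each of the two expectations in Proposition~\ref{p.stable} is at most $2\E\ip b{x^\lambda-x^{-\lambda}}+2\gamma mn+o(mn)$. Let $\lambda\downarrow0$ and then $\gamma\downarrow0$.
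\end{proof}

\subsection{Outline}
If Proposition~\ref{p.kink} fails, two almost optimal families differ on a positive fraction of the vertices, in a way that is correlated with $b$. Along any wall between them, the alternating sum of the values is an increment of the potential.

Suppose that two walls are seen near a typical cell. Planarity forces them to approach each other again and again, and at these places their potentials are close. This determines any one value on the walls from the remaining data. But that value can be changed a little without moving either family. So there is only one wall.

A single wall can be flipped inside $Q_L$ at a cost of order $L\sqrt\tau$. A shift of the values in the direction $-b$, whose relative entropy is bounded in $L$, more than pays for the flip. Such a shift would turn a typical watermelon into a very atypical one, which is impossible.

The gradient of $X^k$ as a function of $Z$ is $\Phi'(Z)x^0$. Proposition~\ref{p.stable}(1) therefore shows that the Stein kernel of $X^k$ concentrates, and this gives Theorem~\ref{t.clt}. Part (2) lets us compute the covariance from a regularized optimizer that depends only on sums over long blocks. Those sums forget the law $\nu$, and this gives Theorem~\ref{t.gue}.

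\subsection{Organization}
Sections~\ref{s.walls} and~\ref{s.flip} prove Proposition~\ref{p.kink}. Theorems~\ref{t.clt}, \ref{t.gue} and~\ref{t.hard} are proved in Sections~\ref{s.clt}, \ref{s.gue} and~\ref{s.hard} respectively.

\section{Not more than one: Counting the walls}\label{s.walls}

In this section and the next, we suppose that Proposition~\ref{p.kink} fails. Index the sequence by $N$. By monotonicity in $\lambda$, there is a subsequence along which $|\mathsf H|^{-1}\E\ip b{x^\lambda-x^0}$ has a limit $M(\lambda)$ for every small rational $\lambda$, and
\[
\Delta:=M(0+)-M(0-)>4\gamma .
\]
Choose $\lambda_N\downarrow0$ so slowly that the same quantity, evaluated at $\pm\lambda_N$, tends to $M(0\pm)$. Write
\[
w=\xi^{\lambda_N},\qquad x=x^{\lambda_N},\qquad x'=x^{-\lambda_N}.
\]
Let $H$ and $H'$ be the heights of $x$ and $x'$. Let $\Psi$ and $r$ be a potential and its slacks for $w$. Choose the root uniformly among the cells contained in $\mathsf H$, independently of everything else.

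\subsection{The view from a typical cell}
By \eqref{e.dual}, \eqref{e.max} and the optimality of $x'$,
\[
\E\ip r{e(x^*)}\le Cm^2\sqrt\tau,\qquad\ip r{e(x')}\le2\lambda_N\tau^{-1/2}\ip b{x-x'}\le C\lambda_Nm^2\sqrt\tau .
\]
For a cell $B$, put $\rho_B=\tau^{-1/2}\sum_{v\in B}(r_0+r_1/\tau+r_2)$. By the first bound and Lemma~\ref{l.interior}, the sum of $\rho_B$ over cells of depth at least $\delta m$ has mean at most $Cm^2/\delta$. By Markov's inequality, for each $\eta>0$ there is thus an $A$ such that, for every $L$,
\begin{equation}\label{e.rho}
\limsup_N\,\P\Big(\sum_{B\subset Q_{3L}}\big(\rho_B+\tau^{-2}V_B^4\big)>AL^2\Big)\le\eta .
\end{equation}
The second bound gives, for every $L$,
\begin{equation}\label{e.tight}
\tau^{-1/2}\ip r{e(x')}_{Q_L}\longrightarrow0\quad\text{in probability.}
\end{equation}
By \eqref{e.slack}, the increments of $\Psi$ along a row are sums of $w$, $-r_0$ and $r_2$. Each cell also has a jump edge with $r_1\le\sqrt\tau\rho_B$. Hence the oscillation of $\tau^{-1/2}\Psi$ on $Q_L$ is tight.

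Consider the walls of $x$ and $x'$. \emph{Mark} a node of a wall if it is an end of a jump edge of that wall, or if its time lies in $\tau\Z$. The \emph{arc} from a marked node $a$ to the next one, $a^\to$, is either a jump edge or a piece of one row spanning at most $\tau$ steps. The number of marked nodes in a cell has bounded mean. Define
\[
\mathrm{len}(a)=\tau^{-1}\#\{\text{hole edges of the arc}\},\qquad S(a)=\pm\tau^{-1/2}\sum\xi_v .
\]
The sum is over these hole edges, and the sign is positive if the arc runs forward in time.

A \emph{test interval} of a cell is the cell itself if $\tau=1$. Otherwise it is the set of vertices of the cell with $s\bmod\tau\in[\theta\tau,\theta'\tau]$, for some rationals $0<\theta<\theta'<1$.

For each cell, indexed relative to the root, we record the following data:
\begin{itemize}
\item the averages over the cell of $e_0$, $\tau e_1$ and $e_2$, for both families, and the average of $b(x-x')$;
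\item the values of $H$ and $H'$ at its first vertex;
\item its marked nodes $a$, each with $a^\to$, the level, $\mathrm{len}(a)$, $S(a)$, the value $\psi(a)=\tau^{-1/2}\Psi(a)$, and the test intervals contained in the arc.
\end{itemize}
Heights, levels and potentials are normalized at the root. These data are tight, and we pass to a subsequence along which they converge in law.

The law of the root is asymptotically invariant under shifts. So the limit is stationary under $\Z^2$, up to the normalizations. In the limit, a wall is an orbit of $a\mapsto a^\to$, and is either finite or doubly infinite. The level is constant on a wall. By \eqref{e.slack} and \eqref{e.tight},
\begin{equation}\label{e.increment}
\psi(a^\to)-\psi(a)=S(a).
\end{equation}
The next three lemmas concern this limit.

\subsection{Two walls keep meeting}
Fix integers $d$ and $q$. An \emph{encounter} is a pair $(a,a')$ of marked nodes on distinct infinite walls, whose cells are within distance $d$, and such that at most $q$ marked nodes lie within distance $d+2$ of $a$. We order the encounters of a given ordered pair of walls $(W,W')$ by the position of $a$ along $W$, and then by that of $a'$ along $W'$.

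\begin{lemma}\label{l.meet}
Almost surely, no pair of walls has a first or a last encounter.
\end{lemma}

\begin{proof}
Let $F_L$ count the first and last encounters with $a\in Q_L$. By stationarity, it suffices to prove that $\E F_L=O(L)$. Let $W_L$ count the infinite walls with a marked node in $Q_{L+d}$. Each of them has a marked node in the boundary layer of this box, so $\E W_L=O(L)$.

An unordered pair of walls contributes at most four to $F_L$. We may therefore select $c(d,q)F_L$ of these encounters so that they belong to distinct unordered pairs, and so that the squares of radius $d$ about their first nodes are disjoint. From each of the $W_L$ walls take a finite piece containing all its marked nodes in $Q_{L+d}$. Any finite pattern in the limit also occurs on the lattice, so these pieces can be drawn as disjoint plane curves. At most $q$ of them meet any selected square.

Keep each curve independently with probability $1/2$. With probability at least $2^{-q}$, the two curves of a given selected encounter are kept, and all others that meet its square are discarded. In this case, join the two curves by a segment inside the square that crosses neither. Contracting the kept curves produces a simple planar graph with at most $W_L$ vertices, and hence at most $3W_L$ edges. Therefore $2^{-q}c(d,q)F_L\le3W_L$.
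\end{proof}

If a pair $(W,W')$ has encounters, they thus form a sequence $(a_j,a'_j)_{j\in\Z}$, and $a_j$ tends to the two ends of $W$ as $j\to\pm\infty$. Let $D_j$ be the signed sum of $S$ along $W$ from $a_0$ to $a_j$, minus the signed sum along $W'$ from $a'_0$ to $a'_j$.

\begin{lemma}\label{l.balance}
Almost surely, the following hold.
\begin{enumerate}
\item The sum of $S$ around each finite wall is zero.
\item For all $d$ and $q$, and each pair of walls that has encounters, the empirical distributions of $(D_j)_{0\le j\le J}$ and $(D_{-j})_{0\le j\le J}$ converge to the same probability measure as $J\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{e.increment}. The same identity shows that $D_j$ differs from $\psi(a_j)-\psi(a'_j)$ by a constant.

The encounters form a stationary marked point process of finite intensity. By Lemma~\ref{l.meet}, passing to the next encounter of the same pair is a bijection of this process, and it commutes with translations. By mass transport, it preserves the Palm measure. Apply Birkhoff's theorem to this map and to its inverse, for bounded continuous functions of $\psi(a)-\psi(a')$. The two maps have the same invariant $\sigma$-field, so the two limits agree.
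\end{proof}

The conclusions of Lemma~\ref{l.balance} involve only the marked nodes, their successors and $S$. They do not involve the potential, which may react to a local change in an uncontrolled way.

\begin{lemma}\label{l.one}
Almost surely, if some marked node has positive length, then there is exactly one infinite wall, and it contains every marked node of positive length.
\end{lemma}

\begin{proof}
Fix a test interval $I$ and $\eta\in(0,1)$. Before passing to the limit, set $\widetilde Z=Z+\eta|I|^{-1/2}\one_I$, leave $U$ unchanged, and let $\tilde x$ and $\tilde x'$ be the resulting families. Given $U$ and the root, the density of $\widetilde Z$ with respect to $Z$ has second moment $\exp(\eta^2/(1-t^2))$. In particular, their total variation distance is at most $C\eta$.

The change raises the values on $I$ and no others. So $\tilde x=x$ if $x$ covers $I$, and also if $\tilde x$ avoids $I$. Consequently,
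\[
\P(x\text{ avoids }I,\ \tilde x\ne x)=\P(x\text{ avoids }I)-\P(\tilde x\text{ avoids }I)\le C\eta .
\]
The same applies to $x'$.

If the arc of a marked node $a$ contains $I$, then one family covers $I$ and the other avoids it. Outside an event of probability $C\eta$, neither family then changes. The marked nodes and their successors stay the same, as do the sums $S$, except that $S(a)$ changes by
\[
\pm\tau^{-1/2}\sum_{v\in I}\big(\Phi(\widetilde Z_v)-\Phi(Z_v)\big).
\]
If $\tau=1$, the size of this change has a fixed law with no atom at zero. If $\tau\to\infty$, it converges in probability to $\eta\sqrt{\theta'-\theta}\,\E\Phi'(Z_v)>0$.

Take a joint subsequential limit of the original and the changed data. The second moment bound passes to the limit. So the changed limit is absolutely continuous with respect to the original one, and both satisfy Lemma~\ref{l.balance}.

A nonzero change of $S(a)$ alone violates part (1) of that lemma if $a$ lies on a finite wall. Suppose instead that $a$ lies on an infinite wall $W$, and that another infinite wall $W'$ exists. The pair has an encounter for some $d$ and $q$. The change translates one of the two limit measures in part (2) relative to the other, and so violates part (2).

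Hence the probability that $I$ lies in an arc of one of these two kinds is at most $C\eta$. Let $\eta\downarrow0$. There are countably many test intervals, and every arc of positive length contains one.
\end{proof}

\subsection{Returning to the lattice}
For an integer $c$, let $x^{(c)}$ be obtained from $x$ by changing it to $x'$ along the walls of level $c$. Up to a constant, its height is $H+\one_{\{H'-H>c\}}$.

\begin{proposition}\label{p.local}
For every $\delta>0$,
\begin{equation}\label{e.flat}
\lim_{L\to\infty}\liminf_N\,\P\big(H\text{ is within $\delta L$ of an affine function on }Q_{3L}\big)=1 .
\end{equation}
Moreover, there are $\kappa,p>0$ with the following property. For every $\delta>0$, all large $L$, and then all large $N$, with probability at least $p$ both of the following hold:
\begin{enumerate}
\item $H$ is within $\delta L$ of a $\kappa$-regular affine function $\ell$ on $Q_{3L}$;
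\item for some integer $c$, we have $\ip b{x-x^{(c)}}_{Q_L}\ge0.9\,\Delta|Q_L|$.
\end{enumerate}
\end{proposition}

\begin{proof}
In the limit, $H$ and $H'$ have stationary integrable increments and are monotone in each variable. By the ergodic theorem, each of them is, in probability, within $o(L)$ of a linear function on $Q_{3L}$, whose slope is translation invariant. This gives \eqref{e.flat}. Let $p_0,p_1,p_2$ be the ergodic means of the cell averages of $e_0,\tau e_1,e_2$ for $x$, and define $p'_0,p'_1,p'_2$ likewise for $x'$. By summation over $Q_L$, these are the values of $e_0,\tau e_1,e_2$ for the two slopes.

The ergodic mean of the cell average of $b(x-x')$ has expectation $\Delta$. So it is at least $\Delta$ on an invariant event $E$ of positive probability. On $E$ there are arcs of positive length, and Lemma~\ref{l.one} places them all on one wall. They therefore share a level, which gives (2) on $E$.

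It remains to show that $p_0,p_1,p_2>0$ on $E$. On a set of cells of positive density, $H'-H$ is within a bounded distance of the level of the wall. So $H'-H$ has zero slope, and $p_j=p'_j$. A stationary non-negative field has positive ergodic mean unless it vanishes identically. It is thus enough to find, for each type of edge, a cell in which one of the families has a positive average.

An arc of positive length provides holes. If $\tau\to\infty$, it also provides stays. If there were no jumps, the unique infinite wall would lie in one row. If $\tau=1$ and there were no stays, it would lie in one line $s-i=\text{constant}$. A stationary configuration cannot single out one such line. Hence $p_j>0$ for each $j$. We conclude by choosing $\kappa$ so small that $E\cap\{2\kappa<p_j<1/(2\kappa)\text{ for all }j\}$ has positive probability.
\end{proof}

\section{Not even one: Excluding a predictable wall}\label{s.flip}

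\begin{proof}[Proof of Proposition~\ref{p.kink}]
We continue the argument by contradiction. Choose $A$ in \eqref{e.rho} for $\eta=p/4$. Let $\mathcal E$ be the event that $Q_{3L}\subset\mathsf H$, that both properties in Proposition~\ref{p.local} hold, and that
\[
\sum_{B\subset Q_{3L}}(\rho_B+\tau^{-2}V_B^4)\le AL^2,\qquad\ip r{e(x')}_{Q_{3L}}\le\sqrt\tau .
\]
It has probability at least $p/2$. We shall choose a large constant $K$, then a small rational $\lambda$, then a small $\delta$, then a large $L$, and finally a large $N$. Constants $C$ and $C_1$ may depend on $\kappa$, $A$ and $G$, but not on these five parameters. A term $o(1)$ tends to zero in probability as $N\to\infty$ and then $L\to\infty$.

\smallskip
\noindent\emph{Step 1: the wall can be flipped at boundary cost.}
Work on $\mathcal E$, and put $F=\one_{\{H'-H>c\}}$. Let $\chi$ be a $(2/L)$-Lipschitz function with values in $[0,1]$, equal to one on $Q_L$ and to zero off $Q_{2L-2}$. Let $H^\flat$, with field $x^\flat$, be obtained by pasting $\ell$ into $H$ on $Q_{2L}$. Let $y$ be the field of the height function
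\[
(1-\eta_L)(H+\chi F)+\eta_LH^\flat,\qquad\eta_L=\frac2{\kappa L}.
\]
On each edge, $e(H+\chi F)$ is a convex combination of $e(x)$ and $e(x')$ plus an error. The error is supported in $Q_{2L}$ and bounded by $(2/L)(1,1/\tau,1)$. There $\eta_Le(H^\flat)=\eta_Le(\ell)$ is at least as large, so $y\in\cP$.

The same description gives
\[
\ip r{e(H+\chi F)}\le\ip r{e(x')}_{Q_{2L}}+\frac{2\sqrt\tau}L\sum_{B\subset Q_{2L}}\rho_B\le CL\sqrt\tau .
\]
Both $H$ and $H^\flat$ are close to $\ell$, so $x$ and $x^\flat$ have variation at most $CL^2$ along the rows of $Q_{3L}$. Lemma~\ref{l.var} yields $|\ip w{x-x^\flat}|\le CL^2\sqrt\tau$. By \eqref{e.dual} and property (2) of Proposition~\ref{p.local},
\begin{equation}\label{e.y}
\ip w{x-y}\le C_1L\sqrt\tau,\qquad\ip b{x-y}_{Q_L}\ge(0.9\,\Delta-o(1))|Q_L| .
\end{equation}

\smallskip
\noindent\emph{Step 2: a shift of bounded entropy pays for the flip.}
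Set
\[
\epsilon=\frac K{L\sqrt\tau},\qquad\widetilde Z=Z-\epsilon\,u\,\one_{Q_L}.
\]
A tilde now denotes a quantity computed from $(\widetilde Z,U)$. The shift depends only on $U$ and the root, and its squared norm is at most $9K^2$. For every event $E$ depending on the fields and the root, the Cauchy-Schwarz inequality gives
\begin{equation}\label{e.contig}
\P(\widetilde E)\le C_K\,\P(E)^{1/2},\qquad C_K=\exp\big(9K^2/(2-2t^2)\big).
\end{equation}

We have
\[
\big|\epsilon^{-1}(\tilde\xi_v-\xi_v)+u_v\Phi'(Z_v)\big|\le\int_{-1}^1|\Phi'(Z_v+\epsilon h)-\Phi'(Z_v)|\,dh\qquad(v\in Q_L),
\]
and the right side tends to zero in mean as $\epsilon\to0$. Since $\lambda_N\to0$, the law of large numbers gives
\begin{equation}\label{e.linear}
\sum_{v\in Q_L}\big|\epsilon^{-1}(\tilde w_v-w_v)+b_v\big|\le(\gamma+o(1))|Q_L| .
\end{equation}
By the optimality of $\tilde x$ for $\tilde w$ and of $x$ for $w$,
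\[
\ip{\tilde w-w}{\tilde x-y}\ge\ip w{y-\tilde x}\ge\ip w{y-x}\ge-C_1L\sqrt\tau .
\]
Dividing by $\epsilon$ and using \eqref{e.linear}, we get $\ip b{\tilde x-y}_{Q_L}\le(\gamma+C_1/K+o(1))|Q_L|$. Recall that $\gamma<\Delta/4$, and fix $K=10C_1/\Delta$. By \eqref{e.y}, on $\mathcal E$ and outside an event of vanishing probability,
\begin{equation}\label{e.drop}
\ip b{x-\tilde x}_{Q_L}\ge\Delta|Q_L|/2 .
\end{equation}

\smallskip
\noindent\emph{Step 3: the shift does not change the slope.}
By \eqref{e.flat} and \eqref{e.contig}, with probability tending to one, $\widetilde H$ is within $\delta L$ of an affine function $\tilde\ell$ on $Q_{3L}$.

Every wall of $x$ and $\tilde x$ contains a hole edge in $Q_L$. Otherwise, exchanging the two families along that wall would preserve $\ip wx+\ip{\tilde w}{\tilde x}$, contrary to uniqueness. So $\widetilde H-H$ attains all its values on $Q_L$.

Let $\omega$ be the oscillation of $\tilde\ell-\ell$ on $Q_L$. Its oscillation on $Q_{3L}$ is at least $2\omega$. Hence $2\omega-4\delta L\le\omega+4\delta L$, so $\omega\le8\delta L$. Therefore, for some constant $h$, the function $\widetilde H-h$ is within $C\delta L$ of $\ell$ on $Q_{3L}$.

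\smallskip
\noindent\emph{Step 4: the shifted watermelon can be improved under a fixed bias.}
Let $z$ be obtained by pasting $\widetilde H-h$ into $H$ on $Q_L$. Let $z'$ be obtained by pasting $H+h$ into $\widetilde H$ on $Q_L$. The transition zone has at most $C\delta L^2$ cells. Each of $x,\tilde x,z,z'$ has variation at most $C\delta L^2$ along its rows, because each height is within $C\delta L$ of a translate of $\ell$. By Lemma~\ref{l.var}, each has $w$-weight at most $C\delta^{3/4}L^2\sqrt\tau$ in absolute value there.

Inside $Q_L$ we have $z'-\tilde x=-(z-x)$. Since $\ip w{z-x}\le0$, we obtain, using \eqref{e.drop} for the second bound,
\[
\ip w{z'-\tilde x}\ge-C\delta^{3/4}L^2\sqrt\tau,\qquad\ip b{z'-\tilde x}\ge(\Delta/2-C\delta)|Q_L| .
\]
Now $\xi^\lambda=w+(\lambda-\lambda_N)\tau^{-1/2}b$, and $\sum_v|\tilde\xi^\lambda_v-\xi^\lambda_v|$ has mean at most $CKL\sqrt\tau$. Also $|Q_L|\ge4L^2\tau$. If $\delta$ is small in terms of $\lambda$, and $L$ and $N$ are large, it follows that
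\begin{equation}\label{e.improve}
\P\big(\ip{\tilde\xi^\lambda}{z'-\tilde x}\ge\lambda\Delta L^2\sqrt\tau\big)\ge p/4 .
\end{equation}

\smallskip
\noindent\emph{Step 5: such improvements are rare.}
Let $\mathcal G\ge0$ be the maximum of $\ip{\xi^\lambda}{z-x}$ over those $z\in\cP$ whose height equals $H$ off $Q_{2L}$. If the centres of the boxes lie on a translate of $5L\Z^2$, the corresponding improvements can be made simultaneously. Their sum is at most
\[
\ip{\xi^\lambda}{x^\lambda-x}=\ip w{x^\lambda-x}+(\lambda-\lambda_N)\tau^{-1/2}\ip b{x^\lambda-x}\le\lambda\tau^{-1/2}\ip b{x^\lambda-x}.
\]
Sum over the $25L^2$ translates and divide by the number of cells. This gives
\[
\limsup_N\tau^{-1/2}\,\E\mathcal G\le25L^2\lambda\,\big(M(\lambda)-M(0+)\big).
\]
By Markov's inequality and \eqref{e.contig},
\[
\limsup_N\,\P\big(\widetilde{\mathcal G}\ge\lambda\Delta L^2\sqrt\tau\big)\le5C_K\Big(\frac{M(\lambda)-M(0+)}\Delta\Big)^{1/2}.
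\]
The right side does not depend on $\delta$ or $L$. Choose $\lambda$ so that it is less than $p/4$. This contradicts \eqref{e.improve}.
\end{proof}

\section{Gaussian fluctuations and Stein's method}\label{s.clt}

Let $F$ be a function of $Z$ in the Gaussian Sobolev space $W^{1,2}$. Let $Z^*$ be an independent copy of $Z$, and put
\[
\mathcal T=\int_0^1\big\langle\nabla F(Z),\nabla F\big(tZ+\sqrt{1-t^2}\,Z^*\big)\big\rangle\,dt .
\]
We use the following standard facts; see \cite[Section 5]{C09} and \cite[Chapter 5]{NP}:
\begin{equation}\label{e.stein}
\Var F=\E\mathcal T,\qquad d_{\mathrm{TV}}\Big(\frac{F-\E F}{\sqrt{\Var F}},\,N(0,1)\Big)\le\frac{2\,\E|\mathcal T-\E\mathcal T|}{\Var F}.
\end{equation}
From now on, $x_k(Z)$ denotes the $k$-geodesic watermelon. As a maximum of finitely many Sobolev functions, $X^k$ lies in $W^{1,2}$, with gradient $\Phi'(Z)x_k(Z)$. With $U$ as in Section~\ref{s.tool}, define
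\[
R_t=\frac1{mn}\big\langle\Phi'(Z)x_k(Z),\,\Phi'(U)x_l(U)\big\rangle .
\]

\begin{lemma}\label{l.overlap}
If $(k,m,n)$ and $(l,m,n)$ are admissible sequences, then $\Var R_t\to0$ for each $t\in[0,1)$.
\end{lemma}

\begin{proof}
Proposition~\ref{p.stable}(1) shows that $R_t-\E[R_t\mid U]\to0$ in $L^1$. By symmetry, the same holds with $Z$ in place of $U$. We have $0\le R_t\le(mn)^{-1}\sum_v\Phi'(Z_v)\Phi'(U_v)$, and this average converges in $L^2$. So both limits hold in $L^2$.

The correlation of a function of $Z$ with a function of $U$ is at most $t$, as one sees from Hermite expansions. Hence
\[
\Var R_t=\Cov\big(\E[R_t\mid Z],\E[R_t\mid U]\big)+o(1)\le t\Var R_t+o(1).\qedhere
\]
\end{proof}

Let $F$ be a fixed linear combination of weights $X^{k_j}$, with each $(k_j,m,n)$ admissible. Lemma~\ref{l.overlap} and dominated convergence give
\begin{equation}\label{e.kernel}
\E|\mathcal T-\E\mathcal T|=o(mn).
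\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.clt}]
The Poincar\'e inequality gives $\Var X^k\le mn\,\E\Phi'(Z_v)^2$. Projection onto linear functions of $Z$ gives
\[
\Var X^k\ge\sum_v(\E\,\partial_vX^k)^2\ge\frac1{mn}\big(\E\ip{\Phi'(Z)}{x_k}\big)^2 .
\]
The watermelon covers at least $\varepsilon mn$ vertices. Choose $a>0$ with $\P(\Phi'(Z_v)<a)\le\varepsilon/2$. Then $\E\ip{\Phi'(Z)}{x_k}\ge a\varepsilon mn/2$, so the variance has order $mn$. Now apply \eqref{e.stein} and \eqref{e.kernel}.
\end{proof}

\section{Thin rectangles: Identifying the covariance}\label{s.gue}

Let $m/n\to0$, so that $\tau\to\infty$, and set $k=\lfloor\alpha m\rfloor$ and $l=\lfloor\beta m\rfloor$. By \eqref{e.stein}, \eqref{e.kernel} and the Cram\'er-Wold device, Theorem~\ref{t.gue} will follow once we know that
\begin{equation}\label{e.cov}
\frac{\Cov(X^k,X^l)}{mn}=\int_0^1\E R_t\,dt\longrightarrow\mathcal K(\alpha,\beta).
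\end{equation}
We first show that the limit does not depend on the law, and then compute it for the exponential law.

\subsection{The covariance forgets the law}

\begin{proposition}\label{p.forget}
For two laws of mean zero and variance one that satisfy Assumption A, the values of $\Cov(X^k,X^l)$ differ by $o(mn)$.
\end{proposition}

\begin{proof}
Let $\delta\to0$ slowly, at a rate to be specified, with $\delta\tau\to\infty$. Cut each row of $R$ into \emph{blocks} of length between $\delta\tau$ and $3\delta\tau$. Let $\bar\xi$ be obtained from $\xi$ by averaging over each block.

For a family $y$, a block on which $y$ is constant contributes nothing to $\ip{\xi-\bar\xi}y$. There are at most $2m^2$ other blocks, and $|\ip{\bar\xi}y_B|\le V_B$ on each. By Lemma~\ref{l.var},
\[
\E\max_{y\in\cP}|\ip{\xi-\bar\xi}y|\le Cm^{3/2}\Big(\sum_B\E V_B^4\Big)^{1/4}\le C\delta^{1/4}m^{3/2}n^{1/2}.
\]
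Let $y_k(Z)$ be the Euclidean projection of $\delta^{-1}\sqrt\tau\,\bar\xi$ onto the convex set $\cP\subset[0,1]^R$. It maximizes $\ip{\bar\xi}y-\delta|y|^2/(2\sqrt\tau)$ over $\cP$. Hence
\[
\E\ip\xi{x_k-y_k}\le C\delta^{1/4}m^{3/2}n^{1/2}=o(m^{3/2}n^{1/2}).
\]
Apply Proposition~\ref{p.stable}(2) twice, the second time with $Z$ and $U$ exchanged. For each $t<1$, we obtain
\[
\E R_t=\frac1{mn}\E\big\langle\Phi'(Z)y_k(Z),\Phi'(U)y_l(U)\big\rangle+o(1).
\]

We next remove the factors $\Phi'$. Put $c(t)=\E\,\Phi'(Z_v)\Phi'(U_v)$ and $\zeta_v=\Phi'(Z_v)\Phi'(U_v)-c(t)$. The field $q=y_k(Z)y_l(U)$ takes values in $[0,1]$ and has total variation at most $4m^2$ along the rows. On each block,
\[
|\ip\zeta q_B|\le\Big|\sum_B\zeta\Big|+\operatorname{osc}_B(q)\sum_B|\zeta| .
\]
The first terms have total mean at most $Cmn/\sqrt{\delta\tau}$. Since $\sum_B\operatorname{osc}_B(q)^2\le4m^2$, the Cauchy-Schwarz inequality bounds the total mean of the second terms by $Cm\sqrt{mn\delta\tau}\le C\sqrt\delta\,mn$. Thus
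\[
\E R_t=\frac{c(t)}{mn}\,\E\ip{y_k(Z)}{y_l(U)}+o(1).
\]

The last inner product depends only on the independent pairs $|B|^{-1/2}\sum_{v\in B}(\Phi(Z_v),\Phi(U_v))$. Their correlation is $\varrho(t)=\E\,\Phi(Z_v)\Phi(U_v)$. By the central limit theorem, they can be coupled to Gaussian pairs of the same covariance, with an $L^2$ error that tends to zero as $\delta\tau\to\infty$. This holds uniformly in $t$, since the fourth moments are bounded. We let $\delta\to0$ so slowly that the error is $o(\delta^{3/2})$ for both laws.

On a block, $\delta^{-1}\sqrt\tau\,\bar\xi$ is the normalized sum times a factor of at most $\delta^{-3/2}$. Projection onto a convex set is a contraction. So the passage to Gaussian pairs changes the mean inner product by $o(mn)$. We conclude that
\[
\E R_t=c(t)\,O_N(\varrho(t))+o(1),
\]
where the function $O_N:[0,1]\to[0,1]$ is the same for both laws. Hermite expansion gives $\varrho'=c$, $\varrho(0)=0$ and $\varrho(1)=1$. By dominated convergence, $\int_0^1\E R_t\,dt=\int_0^1O_N(\varrho)\,d\varrho+o(1)$ for both laws.
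\end{proof}

\subsection{The exponential law}

\begin{proof}[Proof of Theorem~\ref{t.gue}]
By Proposition~\ref{p.forget}, it suffices to prove \eqref{e.cov} for exponential values of mean one. Then $(X^k)_k$ has the law of $(\Lambda_1+\dots+\Lambda_k)_k$. Here $\Lambda_1\ge\dots\ge\Lambda_m$ are the eigenvalues of $AA^*$, and $A$ is an $m\times n$ matrix of independent standard complex Gaussians \cite{J00,Do}. The remaining computation is classical; compare \cite{J98,BD}.

Put $\mu_i=(\Lambda_i-n)/\sqrt{mn}$. These points form an orthogonal polynomial ensemble. Its Jacobi matrix $J$, indexed by $j\ge0$, has entries
\[
J_{jj}=\frac{2j-m+1}{\sqrt{mn}},\qquad J_{j-1,j}=\sqrt{\frac{j(j+n-m)}{mn}} .
\]
For $j\le2m$, these equal $o(1)$ and $\sqrt{j/m}+o(1)$ respectively. For polynomials $f$ and $g$,
\[
\E\sum_if(\mu_i)=\sum_{j<m}f(J)_{jj},\qquad\Cov\Big(\sum_if(\mu_i),\sum_ig(\mu_i)\Big)=\sum_{i<m\le j}f(J)_{ij}\,g(J)_{ij}.
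\]
It follows that the moments of the empirical measure converge in $L^2$ to those of the semicircle law $\mu_{\rm sc}$. It also follows that the covariance tends to $\sum_{j\ge1}j\hat f_j\hat g_j$, where
\[
\hat f_j=\frac1\pi\int_0^\pi f(2\cos\varphi)\cos j\varphi\,d\varphi=\frac2{\pi j}\int_0^\pi f'(2\cos\varphi)\sin\varphi\,\sin j\varphi\,d\varphi .
\]
This limit is a continuous bilinear function of $f',g'\in L^2(\mu_{\rm sc})$.

The Poincar\'e inequality for the entries of $A$ gives
\[
\Var\Big(\sum_{i\le k}\mu_i-\sum_if(\mu_i)\Big)\le\frac Cm\,\E\sum_i\frac{\Lambda_i}n\big(\one_{i\le k}-f'(\mu_i)\big)^2\longrightarrow C\int\big(\one_{(2\cos\theta_\alpha,2]}-f'\big)^2d\mu_{\rm sc}.
\]
Approximate the indicators for $\alpha$ and $\beta$ by polynomials in $L^2(\mu_{\rm sc})$. We find that the left side of \eqref{e.cov} tends to
\[
\frac4{\pi^2}\sum_{j\ge1}\frac1j\int_0^{\theta_\alpha}\sin\varphi\,\sin j\varphi\,d\varphi\int_0^{\theta_\beta}\sin\psi\,\sin j\psi\,d\psi .
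\]
This equals $\mathcal K(\alpha,\beta)$, because
\[
\sum_{j\ge1}\frac{\sin j\varphi\,\sin j\psi}j=\frac12\log\left|\frac{\sin\frac{\varphi+\psi}2}{\sin\frac{\varphi-\psi}2}\right|.\qedhere
\]
\end{proof}

\section{Connections to the hard edge of the Laguerre ensemble}\label{s.hard}

Let $m=n$, and let the values be non-negative. Write $D_i=X^n-X^{n-i}$ for the least total value of the holes of a family of $n-i$ paths. These holes lie on the $2i-1$ central antidiagonals. The increments $D_i-D_{i-1}=Y_{n-i+1}$ are non-decreasing in $i$ \cite{Gr,BGHH}.

Each hole of an optimal family of $n-i$ paths has value at most $D_i-D_{i-1}$. Indeed, it may be added to the family as a further path with one vertex.

\begin{lemma}\label{l.cap}
Suppose that $\xi\wedge\theta=\xi'\wedge\theta$ on the $2j-1$ central antidiagonals, and that $Y_{n-j+1}(\xi)<\theta$. Then $D_i(\xi)=D_i(\xi')$ for all $i\le j$.
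\end{lemma}

\begin{proof}
We use induction on $i$. The optimal holes for $\xi$ have values below $\theta$, so $D_i(\xi')\le D_i(\xi)$. By the inductive hypothesis, $D_i(\xi')-D_{i-1}(\xi')<\theta$. So the optimal holes for $\xi'$ also have values below $\theta$, and $D_i(\xi)\le D_i(\xi')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.hard}]
Let $\xi$ be exponential of mean one, so that its increments form the LUE. We first bound $Y_{n-j+1}(\xi)$.

The $2i-1$ central antidiagonals carry $1,2,\dots,i,\dots,2,1$ holes. The constraints $e\ge0$ say exactly that the holes on consecutive antidiagonals interlace. For $i=o(n)$, divide the rows between $i$ and $n-i$ into $2i-1$ consecutive windows, each of order $n/i$ rows. On an antidiagonal with $h$ holes, place one hole at the smallest value in each of the windows $i-h+1,i-h+3,\dots,i+h-1$. These $i^2$ holes interlace, so $\E D_i\le Ci^3/n$. Therefore
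\[
\E Y_{n-j+1}\le\E D_{2j}/j\le Cj^2/n .
\]

Put $\theta=a_nj^2/n$, where $a_n\to\infty$ and $a_n^3j^7/n^2\to0$. Then $Y_{n-j+1}(\xi)<\theta$ with probability tending to one. Let $\xi'$ have law $\nu$. The squared Hellinger distance between the laws of $\xi_v\wedge\theta$ and $\xi'_v\wedge\theta$ is $O(\theta^3)$. The central antidiagonals contain at most $2nj$ vertices, and $nj\theta^3\to0$. So the two capped fields can be coupled to agree there with probability tending to one.

Lemma~\ref{l.cap} now gives the first claim. The second follows from the hard edge limit of the LUE \cite{Fo}.
\end{proof}

\end{document}
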